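# Uniqueness of positive solutions of attractive Schrödinger systems: true in dimensions one and two, false in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider attractive Schrödinger systems in dimensions $N\le2$, with any number of components and arbitrary radially nondecreasing potentials. For a class of nonlinearities containing every irreducible attractive cubic one, each positive solution is the unique global energy minimizer with its masses, up to symmetries. We deduce a complete classification of the positive normalized solutions of cubic systems and the orbital stability of individual vector solitons. We also obtain Sirakov's uniqueness conjecture for arbitrary frequencies and any number of components, whenever the coupling matrix is positive definite. Counterexamples show that both uniqueness theorems fail in dimension three.

## 1. Introduction

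We study the system
$$-\Delta u_i+(V_i(x)+\lambda_i)u_i=f_i(u_1^2,\dots,u_k^2)\,u_i\quad\text{in }\mathbb R^N,\qquad f_i=\partial_iF,\quad 1\le i\le k. \tag{1}$$
Either the *masses* $a_i=\int u_i^2$ or the *frequencies* $\lambda_i$ are prescribed. The main example is the *cubic* case $F(\rho)=\frac12\sum\beta_{ij}\rho_i\rho_j$, with $\beta_{ij}=\beta_{ji}\ge0$. It contains
$$-\Delta u_1+\lambda_1u_1=\mu_1u_1^3+\beta u_1u_2^2,\qquad -\Delta u_2+\lambda_2u_2=\mu_2u_2^3+\beta u_1^2u_2, \tag{2}$$
where $\lambda_i,\mu_i>0$.

Operations such as $u^2$, $|v|$ and $\sqrt\theta\,v$ are componentwise in the arguments of $F$, $f_i$ and the functionals below. Let $\mathcal H=\{v\in H^1(\mathbb R^N,\mathbb C^k):\int V_i^+|v_i|^2<\infty\text{ for all }i\}$, and put
$$E(v)=\sum_i\int\big(|\nabla v_i|^2+V_i|v_i|^2\big)-\int F(|v|^2),\qquad S_a=\{v\in\mathcal H:\|v_i\|_2^2=a_i\text{ for all }i\}.$$
A *positive solution* is a weak solution in $\mathcal H$ with all components positive. We write $t\star v=t^{N/2}v(t\,\cdot)$. The problem is *autonomous* if all $V_i$ are constant.

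### Previous results

*Prescribed masses.* For two components, minimizers were constructed by Gou–Jeanjean [11] in the autonomous case, and by Ikoma–Miyamoto [17] and Deng–He–Zhong [10] with potentials. Compactness arguments of this kind give stability only of the whole set of minimizers.

Uniqueness has been known in special regimes. Examples are the integrable case on the line [14] and planar condensates near the collapse threshold [12, 13]. Even for one equation with a potential, the results of Hajaiej–Song [15] assume that $2V+rV'$ is increasing, and for $N\ge2$ they rest on further hypotheses about the solution branch. The stability of general single-hump vector solitons has long been expected from numerical and linear analysis; see the introduction of [21].

*Prescribed frequencies.* Sirakov [22] conjectured uniqueness for (2) when $\lambda_1=\lambda_2$, and asked for the optimal existence range when $\lambda_1\ne\lambda_2$. After work of Wei–Yao [23] and Chen–Zou [7], the equal-frequency conjecture was settled in 2026 by Chen–Liu–Wei–Yang [6]. They note that their proof depends on the two-component cubic structure and the common frequency. For unequal frequencies there are partial results, such as uniqueness for small $\beta$ [16] or for extreme frequency ratios in $\mathbb R^3$ [2]; see also [7, 24].

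### Hypotheses

Write $F_{ij}=\partial_i\partial_jF$.

- **(V)** Each $V_i$ is a nondecreasing (right-continuous) function of $|x|>0$, and $V_i\in L^q_{\rm loc}(\mathbb R^N)$ for some $q>1$.
- **(F1)** $F\in C^1([0,\infty)^k)\cap C^2((0,\infty)^k)$ and $F(0)=f_i(0)=0$. Each $f_i$ is a nonnegative concave function of $(\rho_1^{2/N},\dots,\rho_k^{2/N})$.
- **(F2)** Call $i,j$ *adjacent* if $F_{ij}>0$ throughout $(0,\infty)^k$. The resulting graph is connected. If $k=1$, then $F''>0$.

Thus the potentials may be constant, trapping, discontinuous, or singular at the origin. For $N\le2$, condition (F1) holds for:

- every cubic $F$;
- the saturable nonlinearity $F=s-\log(1+s)$, with $s=\sum\rho_i$;
- all finite sums of *admissible monomials* $c\prod_{i\in I}\rho_i^{\alpha_i}$, where $c>0$, $\alpha_i\ge1$ and $1<\sum\alpha_i\le1+2/N$.

### Results

In Theorems 1–3 we assume $N\in\{1,2\}$, $k\geq 1$, (V), (F1) and (F2).

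**Theorem 1 (prescribed masses).** *Let $u$ be a positive solution of (1) with masses $a$. Then $u$ minimizes $E$ on $S_a$. Every minimizer, and in particular every positive solution with these masses and any frequencies, has the form*
$$v_j=e^{\mathrm i\theta_j}(t\star u_j)(\cdot-x_0),\qquad 1\le j\le k.$$
*If the problem is not autonomous, then $t=1$ and $x_0=0$. Also $t=1$ whenever*
$$\textstyle\sum_i\rho_if_i(\rho)<(1+2/N)F(\rho)\quad\text{on }(0,\infty)^k. \tag{3}$$

For $N\le3$, let $U_i$ be the unique positive radial $H^1$ solution of $-\Delta U_i+\lambda_iU_i=\mu_iU_i^3$ [19]. Put $\|\varphi\|_\lambda^2=\int|\nabla\varphi|^2+\lambda\varphi^2$ and
$$\gamma_1=\inf_{\varphi\neq0}\frac{\|\varphi\|_{\lambda_2}^2}{\int U_1^2\varphi^2},\qquad\gamma_2=\inf_{\varphi\neq0}\frac{\|\varphi\|_{\lambda_1}^2}{\int U_2^2\varphi^2}.$$

**Theorem 2 (prescribed frequencies).** *Suppose that $F$ is strictly convex on $(0,\infty)^k$, for example cubic with $(\beta_{ij})$ positive definite. For every $\lambda\in\mathbb R^k$, system (1) has at most one positive solution, up to translations in the autonomous case.*

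*For $0<\beta<\sqrt{\mu_1\mu_2}$ and arbitrary $\lambda_1,\lambda_2>0$, system (2) has exactly one positive solution up to translations if $\beta<\min\{\gamma_1,\gamma_2\}$, and none otherwise.*

The existence assertion is due to Ambrosetti–Colorado [1]. Convexity alone would not give uniqueness: (2) has a continuum of positive radial solutions when $\beta=\mu_1=\mu_2$ and $\lambda_1=\lambda_2$.

Consider the evolution $\mathrm i\partial_t\psi_j=(-\Delta+V_j-f_j(|\psi|^2))\psi_j$. The *orbit* of $u$ consists of its componentwise phase rotations and, in the autonomous case, their translates. We call $u$ *orbitally stable* if solutions that conserve the masses and the energy, and start sufficiently close to $u$ in $\mathcal H$, remain arbitrarily close to its orbit.

**Theorem 3 (classification and stability).** *Let $a\in(0,\infty)^k$.*

*(a) Suppose that $N=1$ and $F$ is cubic, or that $F$ is a finite sum of admissible monomials of degree $<1+2/N$ containing a pure power of each $\rho_i$. Then there is exactly one positive solution with masses $a$, up to translations in the autonomous case. It is orbitally stable.*

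*(b) Suppose that $N=2$ and $F$ is cubic. Put*
$$\Gamma(a)=\sup\Big\{\textstyle\int F(|v|^2)\big/\|\nabla v\|_2^2:\ v\in H^1,\ \|v_i\|_2^2=a_i\Big\}.$$
*In the autonomous case, a positive solution with masses $a$ exists if and only if $\Gamma(a)=1$, and it is unique up to translations and dilations. Otherwise, one exists if and only if $\Gamma(a)<1$, and it is unique and orbitally stable.*

Part (a) shows that the radial ground states of [10] are unique when $N=1$ and all coupling exponents there are at least $2$. Smaller coupling exponents are not covered.

**Theorem 4 (the dimension restriction is sharp).**

*(a) For each $N\ge3$ there are $p\in(2,2+4/N)$, $c>0$, and a smooth, bounded, radially increasing $V$ such that $\int(|\nabla u|^2+Vu^2-c|u|^p)$ has two distinct positive radial minimizers of mass one.*

*(b) Let $N=3$ and $0<\mu_2\le\mu_1$. For every sufficiently small $\lambda_1/\lambda_2$, there is $\beta\in(0,\mu_2)$ for which (2) has two distinct positive radial solutions.*

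Thus the three-dimensional theorem of [6] does not extend to unequal frequencies. In (b), $\beta$ depends on the frequencies, so there is no conflict with [2].

### Method

We compare each component with a competitor by matching the heights below which the two densities have equal mass. This is the height function introduced by Delgadino–Yan–Yao [9] for aggregation–diffusion equations. It was later applied to Sobolev seminorms and potential energies [8], and to scalar fractional equations on the line [18].

Our two main ingredients are a sharp kinetic inequality valid up to dimension two (Proposition 7) and a bound for the coupling energy, (12). The linear terms in the resulting estimates cancel exactly because of the equation.

## 2. The shape of positive solutions

In Sections 2–6 the hypotheses of Theorem 1 are in force, except that Lemma 8 also allows $N=3$.

A nonnegative concave function on a half-line is nondecreasing. Hence each $f_i$ is nondecreasing in every variable, and $F_{ij}\ge0$. Concavity also gives $f_i\le C(1+|\rho|^{2/N})$, so $E\in C^1(\mathcal H)$.

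Let $^*$ denote componentwise symmetric decreasing rearrangement. Since $F_{ij}\geq0$, the extended Hardy–Littlewood inequality [3] gives $\int F(|v|^2)\le\int F((|v|^*)^2)$. With the usual rearrangement inequalities for the other terms, we obtain
$$E(|v|^*)\le E(v). \tag{4}$$
Bounded sequences of symmetric decreasing functions in $H^1$ are precompact in $L^p$ for $2<p<2^*$. Since $F(\rho)=o(|\rho|)$ at $0$, the nonlinear term is weakly continuous along such sequences.

**Lemma 5.** *A positive solution $u$ satisfies $\lambda_i+V_i(\infty)>0$ for all $i$. It is radial and radially decreasing, after a translation in the autonomous case.*

*Proof.* By elliptic regularity, $u$ is continuous, is $C^1$ away from the origin, and tends to zero at infinity. If $\lambda_i+V_i(\infty)\le0$, then $u_i$ is positive and superharmonic on $\mathbb R^N$. Since $N\le2$, it is constant, which is impossible.

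We use moving planes, as in [4]. Put $G_i(u)=f_i(u^2)u_i$. Concavity gives $\rho_jF_{ij}\le\frac2Nf_i$, and therefore $u_iu_jF_{ij}\le\frac2N\sqrt{f_if_j}$. Consequently
$$0\le\partial_jG_i(u)\le C\max_lf_l(u^2). \tag{5}$$

Fix a direction, say $x_1$. Let $\Sigma_t=\{x_1>t\}$, and let a superscript $t$ denote reflection in $\partial\Sigma_t$. We allow $t\ge0$, or all real $t$ in the autonomous case. Then $V_i^t\le V_i$ in $\Sigma_t$, and
$$(-\Delta+V_i+\lambda_i)(u_i^t-u_i)=G_i(u^t)-G_i(u)+(V_i-V_i^t)u_i^t. \tag{6}$$

Test with $d_i=(u_i-u_i^t)_+\mathbf 1_{\Sigma_t}$. By (5),
$$G_i(u)-G_i(u^t)\le G_i(u)-G_i(\min\{u,u^t\})\le c(x)|d|\quad\text{in }\Sigma_t,$$
where $c$ is bounded, independent of $t$, and tends to zero at infinity. Thus there are $\delta,L>0$ and $b\in L^q(B_L)$, independent of $t$, with
$$\|\nabla d\|_2^2+\delta\|d\|_2^2\le\int_{B_L}b|d|^2.$$
By the Hölder and Sobolev inequalities, $d=0$ whenever $\{d\ne0\}\cap B_L$ has sufficiently small measure. So $u\le u^t$ in $\Sigma_t$ for $t\ge L$. By continuity, the plane can be moved further from any position at which all $k$ inequalities are strict.

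Suppose $u\le u^t$ in $\Sigma_t$. By (6) and the strong maximum principle, each $u_i^t-u_i$ is positive or identically zero. In the second case, (6) gives $V_i=V_i^t$, and $u_j=u_j^t$ for every $j$ adjacent to $i$. By (F2), all components and all potentials are then symmetric about $\partial\Sigma_t$. For $t>0$, this forces the radial monotone functions $V_j$ to be constant.

In the nonautonomous case the plane therefore reaches $t=0$ in every direction, which proves the claim. In the autonomous case it stops at a finite position, since $u$ decays. That position is a plane of symmetry, beyond which $u$ strictly decreases. All these planes contain the maximum point of $u_1$, and the claim follows again. ∎

Call a positive, continuous, radial function $v\in H^1$ a *profile* if it is $C^1$ with $v'<0$ for $r=|x|>0$.

**Lemma 6.** *Let $u$ be one component of a centered positive solution, and write its equation as $-\Delta u=Wu$. Then $W$ is nonincreasing and $u$ is a profile. Moreover:*

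1. *$r^{N-1}u'$, $r^Nu'^2$ and $r^NW$ tend to zero as $r\to0$;*
2. *$-u'\ge cu$ for large $r$, for some $c>0$;*
3. *$\int_1^\infty r^m(u'^2+u|u'|+|W|u^2)\,dr<\infty$ for every $m$.*

*Proof.* The function $W=f_i-V_i-\lambda_i$ is nonincreasing by Lemma 5. Put
$$p(r)=-r^{N-1}u'(r)=\int_0^rWu\,s^{N-1}ds\ge0.$$
If $p(r_0)=0$ for some $r_0>0$, then $W(r_0)\le0$. Hence $p=0$ beyond $r_0$, which is impossible. So $u$ is a profile. Assertion 1 follows from $p(0+)=0$, $N\le2$, and the monotonicity and local integrability of $W$.

For large $r$ we have $W\le-\delta<0$. There $p$ and $|u'|$ decrease, and
$$p(r)\ge\int_r^\infty|W|u\,s^{N-1}ds\ge\delta r^{N-1}u(r+1).$$
Thus $u(r)\le u(r+1)+|u'(r)|\le(1+\delta^{-1})|u'(r)|$, which proves 2. Assertion 3 follows from the exponential decay of $u$, the boundedness of $u'$ at infinity, and the finiteness of the last integral. ∎

## 3. The kinetic inequality

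Let $u,W$ be as in Lemma 6, and let $v$ be any profile with the same mass $a$. Put $\rho=u^2$ and $\sigma=v^2$. The function
$$s_\rho(r)=\int\min\{\rho,\rho(r)\}\,dx=\int_r^\infty|B_s|\,|\rho'(s)|\,ds$$
is a decreasing $C^1$ diffeomorphism of $(0,\infty)$ onto $(0,a)$. Define
$$T=s_\sigma^{-1}\circ s_\rho,\qquad h=\sigma\circ T.$$
Then $T$ is an increasing $C^1$ diffeomorphism of $(0,\infty)$, and
$$\int(\sigma-h(r))_+=\int(\rho-\rho(r))_+,\qquad T^Nh'=r^N\rho'. \tag{7}$$
Finally, put
$$w=\frac N2\,\rho\Big[\Big(\frac h\rho\Big)^{2/N}-1\Big].$$
Since $2/N\ge1$, we have $w\ge h-\rho$.

**Proposition 7.** *Let $\nu=-dW$, a nonnegative measure on $(0,\infty)$. Then $|B_r|w\in L^1(\nu)$, and*
$$\int|\nabla v|^2-\int|\nabla u|^2\ge\int_0^\infty|B_r|\,w\,d\nu. \tag{8}$$
*Equality implies that $T(r)=r/t$ and $v=t\star u$ for some $t>0$.*

*Proof.* **Step 1: change of variables.** Let $\omega=N|B_1|$. Define the positive functions
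$$\xi=\frac h\rho,\qquad\eta=\frac{h'}{\rho'}=\Big(\frac rT\Big)^N,\qquad\zeta=\eta-\frac{r\eta'}N=\frac{r\eta T'}T.$$
Since $v'(T)^2=h'^2/(4hT'^2)$, we have
$$v'(T)^2\,T^{N-1}T'=\frac{r^Nu'^2\eta}{\xi\,TT'}=r^{N-1}u'^2\,\frac{\eta^{2+2/N}}{\xi\zeta}. \tag{9}$$

**Step 2: an algebraic inequality.** Put
$$g=\frac N2\rho\,\xi^{2/N},\qquad X=\frac g\rho,\qquad Y=\frac{g'}{\rho'},\qquad Z=Y-\frac{rY'}N,$$
and
$$D=\frac{\eta^{2+2/N}}{\xi\zeta}-\Big[\Big(2+\frac2N\Big)Y-X-Z\Big].$$
If $N=2$, then $(X,Y,Z)=(\xi,\eta,\zeta)$. The arithmetic–geometric mean inequality gives
$$D=\frac{\eta^3}{\xi\zeta}+\xi+\zeta-3\eta\ge0.$$
If $N=1$, the relation $\xi'=(\eta-\xi)\rho'/\rho$ gives
$$X=\frac{\xi^2}2,\qquad Y=\xi\eta-\frac{\xi^2}2,\qquad Z=\xi\zeta-\frac{\xi^2}2+\frac{r|\rho'|}\rho(\eta-\xi)^2.$$
Therefore
$$D=\frac{(\eta^2-\xi\zeta)^2}{\xi\zeta}+\Big(2+\frac{r|\rho'|}\rho\Big)(\eta-\xi)^2\ge0.$$
In both cases $X,Y\in C^1$, and $D=0$ only where $\xi=\eta=\zeta$.

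**Step 3: an exact identity.** The equation $(r^{N-1}u')'=-r^{N-1}Wu$ gives, almost everywhere,
$$\Big(\frac{r^N}Nu'^2Y\Big)'=r^{N-1}u'^2\Big(\frac2NY-Z\Big)-\frac{r^N}NWg',$$
$$\big(r^{N-1}uu'X\big)'=r^{N-1}u'^2(2Y-X)-r^{N-1}Wg.$$
Hence the function
$$P=\frac{r^N}Nu'^2Y+r^{N-1}uu'X+\frac{r^N}NWg$$
satisfies, in the sense of measures,
$$dP=r^{N-1}u'^2\Big[\Big(2+\frac2N\Big)Y-X-Z\Big]dr-\frac{r^N}Ng\,d\nu.$$
Combining this with (9), for $0<\varepsilon<L$ we obtain
$$\int_{T(\varepsilon)<|x|<T(L)}|\nabla v|^2=\omega\big(P(L)-P(\varepsilon)\big)+\int_{(\varepsilon,L]}|B_r|g\,d\nu+\int_{\varepsilon<|x|<L}|\nabla u|^2D. \tag{10}$$

**Step 4: boundary terms.** For large $r$, Lemma 6(2) gives
$$|B_{T(r)}|h(r)\le s_\sigma(T(r))=s_\rho(r)\le Cr^N\rho(r).$$
Thus $\xi\le Cr^N$ and $X\le Cr^2$. Since $Y\ge-X$,
$$P\ge-Cr^{N+2}\big(u'^2+u|u'|+|W|u^2\big).$$
By Lemma 6(3), $\limsup_{L\to\infty}P(L)\ge0$.

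Near zero, $\xi$ is bounded and $Y\le C\eta$. By Lemma 6(1), $P\le Cb+o(1)$, where $b=r^Nu'^2\eta$. Suppose that $b\ge c>0$ near zero. Then (9) and $v\in H^1$ imply
$$I(\varepsilon):=\int_0^\varepsilon\frac{dr}{TT'}\longrightarrow0\quad\text{as }\varepsilon\to0.$$
By Cauchy–Schwarz, $\varepsilon^2\le\frac12I(\varepsilon)T(\varepsilon)^2$. So $\eta\to0$, and hence $b\to0$, a contradiction. Therefore $\liminf_{\varepsilon\to0}P(\varepsilon)\le0$.

Passing to the limit in (10) along suitable sequences gives
$$\int|\nabla v|^2\ge\int_0^\infty|B_r|g\,d\nu+\int|\nabla u|^2D.$$
When $v=u$, we have $X=Y=N/2$ and $D=0$. In that case $P\to0$ at zero and along a sequence tending to infinity, so
$$\int|\nabla u|^2=\frac N2\int_0^\infty|B_r|\rho\,d\nu.$$
Subtracting proves the integrability assertion and (8).

Equality forces $D\equiv0$. Then $\eta'=0$ and $\xi=\eta=t^N$ for a constant $t>0$. This says that $T=r/t$ and $v=t\star u$. ∎

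## 4. Proof of Theorem 1

Center $u$ using Lemma 5. First let $v\in S_a$ have profiles as its components. Apply Section 3 to each pair $(u_i,v_i)$ to obtain $\rho_i,\sigma_i,T_i,h_i,w_i,\nu_i$. By the equation,
$$\nu_i=dV_i+m_i\,dr,\qquad m_i=-\frac d{dr}f_i(\rho)=\sum_jF_{ij}(\rho)|\rho_j'|.$$
Both summands of $\nu_i$ are nonnegative, so $|B_r|w_i$ is integrable against each of them.

**Potential energy.** Write $M_\sigma(r)=\int_{B_r}\sigma$. Dropping the index and using (7),
$$M_\sigma(r)-|B_r|h(r)\le\int(\sigma-h(r))_+=M_\rho(r)-|B_r|\rho(r).$$
Equality holds only if $T(r)=r$. Thus $M_\sigma-M_\rho\le|B_r|w$. Fubini's theorem gives
$$\int(V-V(1))\sigma=\int_{(1,\infty)}(a-M_\sigma)\,dV-\int_{(0,1]}M_\sigma\,dV,$$
with all terms finite, and likewise for $\rho$. Subtracting, we get
$$\int V_i(\sigma_i-\rho_i)\ge-\int_0^\infty|B_r|w_i\,dV_i. \tag{11}$$

**Coupling energy.** Fix $x$. As $r$ runs from $0$ to $\infty$, the locally Lipschitz function $F(\min\{h(r),\sigma(x)\})$ decreases from $F(\sigma(x))$ to $0$. Also, $h_i(r)<\sigma_i(x)$ exactly when $|x|<T_i(r)$. Therefore
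$$F(\sigma(x))=\sum_i\int_0^\infty f_i\big(\min\{h(r),\sigma(x)\}\big)\,\mathbf 1_{\{|x|<T_i(r)\}}\,|h_i'(r)|\,dr.$$
Bound $f_i(\min\{h,\sigma(x)\})$ by $f_i(h)$, integrate in $x$, and use (7). This yields
$$\int F(\sigma)\le\sum_i\int_0^\infty f_i(h(r))\,|B_r|\,|\rho_i'(r)|\,dr. \tag{12}$$
When all $T_i$ coincide, the minimum equals $h(r)$ on the region of integration, so (12) is an equality. In particular this holds for $v=u$.

Concavity in (F1) gives the tangent inequality
$$f_i(h)\le f_i(\rho)+\sum_jF_{ij}(\rho)\,w_j.$$
Insert this into (12) and use $F_{ij}=F_{ji}$:
$$\int F(\sigma)-\int F(\rho)\le\sum_j\int_0^\infty|B_r|\,w_jm_j\,dr. \tag{13}$$

**Minimality.** Combining (8), (11) and (13),
$$E(v)-E(u)\ge\sum_i\int_0^\infty|B_r|w_i\,\big(d\nu_i-dV_i-m_i\,dr\big)=0.$$
For general $v\in S_a$, by (4) we may assume that $v$ is symmetric decreasing. Replace $v_i$ by $(v_i-\varepsilon)_+$, convolve with a sufficiently concentrated symmetric decreasing mollifier, add $\varepsilon u_i$, and restore the mass. This produces profiles converging to $v$ in $\mathcal H$. Hence $u$ minimizes $E$ on $S_a$.

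**Equality.** Let $v$ be a minimizer. Then $|v|$ is also a minimizer. By the Lagrange multiplier rule and the strong maximum principle, it is a positive solution. Since $|v_j|>0$ and $\|\nabla v_j\|_2=\|\nabla|v_j|\|_2$, each $v_j$ has constant phase. We may thus assume that $v$ is positive and centered. Its components are profiles by Lemma 6, so equality holds in (8), (11) and (12).

Proposition 7 gives $v_i=t_i\star u_i$ and $T_i=r/t_i$. Suppose $i,j$ are adjacent and $T_j<T_i$. Then $f_i(\min\{h,\sigma(x)\})<f_i(h)$ for $T_j(r)<|x|<T_i(r)$, so (12) is strict. By (F2), all $t_i$ therefore equal a single number $t$.

If some $V_i$ is nonconstant, equality in (11) requires $T_i(r)=r$ for some $r$. Hence $t=1$. No translations were used in this case.

Finally, consider the autonomous case under (3), and suppose $t\ne1$. Exchanging $u$ and $v$ if necessary, assume $t>1$. The functions $\psi_x(s)=\sum_i\rho_i(x)f_i(s^{N/2}\rho(x))$ are concave, and
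$$E(\sqrt\tau\star u)=\text{const}+\tau\|\nabla u\|_2^2-\int\!\!\int_0^1\psi_x(\theta^{2/N}\tau)\,d\theta\,dx.$$
This convex function of $\tau$ is minimal at $1$ and at $t^2$, so it is constant between them. Thus, for almost every $x$, $\psi_x$ is affine on each interval $\theta^{2/N}[1,t^2]$ with $0<\theta\le1$. Since $\psi_x(0)=0$, it is linear on $[0,1]$. Then $F(\rho(x))=\psi_x(1)/(1+2/N)$, contradicting (3). ∎

## 5. Proof of Theorem 2

Put $J(v)=E(v)+\sum\lambda_i\|v_i\|_2^2$. Let $u,v$ be positive solutions with frequencies $\lambda$ and masses $a,b$.

The function $\theta\mapsto J(\sqrt\theta\,v)$ is strictly concave on $(0,\infty)^k$. By (1), it is stationary at $(1,\dots,1)$. If $a\ne b$, Theorem 1 therefore gives
$$J(u)\le J\big(\sqrt{a/b}\;v\big)<J(v).$$
Exchanging $u$ and $v$ gives a contradiction. Hence $a=b$.

By Theorem 1, it remains to exclude dilations in the autonomous case. The limit of $\Delta u_i/u_i$ at infinity is $V_i+\lambda_i>0$, and a dilation multiplies this limit by $t^2$. So $t=1$. This proves the first assertion.

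For system (2), with $N\le3$ and $0\le\beta<\sqrt{\mu_1\mu_2}$, define
$$\Phi_\beta(v)=\max_{\theta\in[0,\infty)^2}J(\sqrt\theta\,v)\quad(v_1,v_2\ne0),\qquad\ell(\beta)=\inf\Phi_\beta.$$
Call a symmetric decreasing positive solution *minimal* if $J(u)=\ell(\beta)$.

**Lemma 8.** *Let $N\le3$ and $0\le\beta<\sqrt{\mu_1\mu_2}$.*

*(a) If also $\beta<\min\{\gamma_1,\gamma_2\}$, a minimal solution exists. For $\beta$ in a compact subinterval of this range, the pairs $(\beta,u)$ with $u$ minimal form a compact subset of $\mathbb R\times H^1$.*

*(b) Put $\kappa=\mu_1-\beta^2/\mu_2$ and $Q(\varphi)=\|\varphi\|_{\lambda_1}^2-\beta\int U_2^2\varphi^2$. Every minimal solution satisfies*
$$\kappa\|u_1\|_4^2\le Q(\varphi)_+/\|\varphi\|_4^2\qquad\text{for all }\varphi\in H^1\setminus\{0\}. \tag{14}$$

*Proof.* (a) The functional $\Phi_\beta$ does not increase under rearrangement. It is unchanged when the components are multiplied by positive constants. If $\|v_i\|_4=1$, then $\Phi_\beta(v)\ge\|v_i\|_{\lambda_i}^4/(2\mu_i)$. Compactness in $L^4$ and lower semicontinuity thus give a symmetric decreasing minimizer $v$.

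The quadratic function $\theta\mapsto J(\sqrt\theta\,v)$ is strictly concave. Its maximizer $\theta$ is unique and depends continuously on its coefficients. Hence $\Phi_\beta$ is differentiable, with
$$\Phi_\beta'(v)\varphi=J'(\sqrt\theta\,v)(\sqrt\theta\,\varphi).$$
It follows that $u=\sqrt\theta\,v\ne0$ solves (2). If $\theta_2=0$, then $u_1=U_1$. Maximality in $\theta_2$ then gives $\|v_2\|_{\lambda_2}^2\le\beta\int U_1^2v_2^2$, contradicting $\beta<\gamma_1$. Likewise $\theta_1>0$. So $u$ is minimal.

Now let $\beta_n\to\beta$, and let $v^n$ be minimal solutions rescaled so that $\|v^n_i\|_4=1$. They minimize $\Phi_{\beta_n}$ and are bounded in $H^1$. Since $\ell$ is upper semicontinuous, a weak limit $v$ minimizes $\Phi_\beta$. Its maximizer $\theta$ has positive entries, and
$$\limsup J_{\beta_n}(\sqrt\theta\,v^n)\le\ell(\beta)=J_\beta(\sqrt\theta\,v).$$
This forces convergence in $H^1$. The maximizers $\theta^n$ then converge as well, which proves compactness.

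(b) As a quadratic form on $\mathbb R^2$, $F(y)\ge\frac\kappa2y_1^2$. Expanding $J(\sqrt\theta\,u)$ about its critical point $(1,1)$ gives
$$J(0,\sqrt t\,u_2)\le J(u)-\tfrac\kappa2\|u_1\|_4^4\qquad(t\ge0).$$
The maximum of the left side over $t$ is at least $J(0,U_2)$, because $U_2$ minimizes $\|\cdot\|_{\lambda_2}/\|\cdot\|_4$. Similarly, expansion about $(s,t)=(0,1)$ gives
$$J(\sqrt s\,\varphi,\sqrt t\,U_2)\le J(0,U_2)+sQ(\varphi)-\tfrac\kappa2s^2\|\varphi\|_4^4.$$
Together with $J(u)\le\Phi_\beta(\varphi,U_2)$, these inequalities prove (14). ∎

Return to $N\le2$. Lemma 8(a) gives existence when $\beta<\min\{\gamma_1,\gamma_2\}$.

Conversely, every centered positive solution $u$ is minimal. Indeed, $\Phi_\beta(u)=J(u)$. For any $v$, choose $\theta$ so that $\sqrt\theta\,v$ has the masses of $u$; Theorem 1 then gives $J(u)\le\Phi_\beta(v)$.

If $\beta\ge\gamma_2$, apply (14) to a minimizing sequence for $\gamma_2$, normalized by $\int U_2^2\varphi^2=1$. Its $L^4$ norms are bounded below and $Q(\varphi)_+\to0$. So $u_1=0$, a contradiction. The case $\beta\ge\gamma_1$ is symmetric. This completes the proof of Theorem 2. ∎

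## 6. Proof of Theorem 3

Uniqueness follows from Theorem 1, since (3) holds in case (a).

After adding constants to the potentials, assume $V_i(\infty)\in\{0,\infty\}$. Call $i$ *trapped* if $V_i(\infty)=\infty$; otherwise $V_i\le0$. Let $e(a)=\inf_{S_a}E$, and let $E_0$ be the energy without potentials. Let $D_a$ consist of the $v\in\mathcal H$ with $\|v_i\|_2^2\le a_i$ for all $i$, with equality for trapped $i$.

We use a device of Lions [20]. Let $w\in\mathcal H$ and $z\in H^1$ be nonnegative, with $z_i=0$ for trapped $i$. The convexity inequality for gradients gives
$$E\big(\sqrt{w^2+z^2}\big)\le E(w)+E_0(z)+\sum_i\int V_iz_i^2-\int R(w^2,z^2), \tag{15}$$
where $R(\rho,\sigma)=F(\rho+\sigma)-F(\rho)-F(\sigma)\ge0$. If $\rho,\sigma\ne0$ and $\rho+\sigma\in(0,\infty)^k$, then (F2) gives
$$R(\rho,\sigma)=\int_0^1\!\!\int_0^1\sum_{i,j}F_{ij}(s\rho+t\sigma)\rho_i\sigma_j\,ds\,dt>0. \tag{16}$$
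Taking a widely spread $z$ with the missing masses in (15) shows that $\inf_{D_a}E=e(a)$.

**Step 1.** *A nonnegative minimizer $w$ on $D_a$ lies in $S_a$, unless $w=0$ and we are in the autonomous case of (b).*

Suppose $\|w_i\|_2^2<a_i$. Replacing $w_i$ by $\sqrt{w_i^2+\varepsilon\varphi^2}$ gives
$$\int\big(f_i(w^2)-V_i\big)\varphi^2\le\int|\nabla\varphi|^2\qquad(\varphi\in C_c^\infty).$$
For $N\le2$ there are cutoffs tending to $1$ whose Dirichlet integrals tend to $0$. Hence $V_i=0$ and $f_i(w^2)=0$.

If $F$ is cubic, it follows that $w_j=0$ for every $j$ adjacent to $i$. Iterating and using (F2), we find that $w=0$ and all potentials vanish. For $N=1$ this is impossible, because dilation gives $e(a)<0$.

In the monomial case, the pure power of $\rho_i$ forces $w_i=0$. By dilation, there is $z$ with only its $i$-th component nonzero, of mass $a_i$, such that $E_0(z)<0$. Then (15) contradicts minimality.

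**Step 2: compactness and stability.** Assume case (a), or the nonautonomous case of (b) with $\Gamma(a)<1$. Each $V_i^-$ is infinitesimally form bounded. By the Gagliardo–Nirenberg inequality, or by the definition of $\Gamma$, the energy is coercive, uniformly for masses near $a$.

Let $v^n\in S_a$ be any minimizing sequence. Along a subsequence, $v^n\rightharpoonup v$ in $\mathcal H$ and $v^n\to v$ almost everywhere. In the autonomous case $e(a)<0$, so by Lions's vanishing lemma [20] we can translate to arrange $v\ne0$.

Put $w=|v|^*$, and let $z$ be a weak limit of $|v^n-v|^*$. Trapped components of $v^n$ converge in $L^2$, so those of $z$ vanish. The Brezis–Lieb lemma, rearrangement, and lower semicontinuity of the kinetic and potential terms give
$$E(w)+E_0(z)\le E(v)+E_0(z)\le e(a),\qquad\|w_i\|_2^2+\|z_i\|_2^2\le a_i.$$
Thus $y=\sqrt{w^2+z^2}$ minimizes $E$ on $D_a$, and the last two terms in (15) vanish. By Step 1, $y\in S_a$.

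Nonzero symmetric decreasing functions are positive near the origin. Hence (16) forces $w=0$ or $z=0$. If $w=0$, then $z=y$ has no zero component. So no index is trapped, and $\int V_iz_i^2=0$ forces $V_i=0$ for all $i$. But in that case we arranged $v\ne0$.

Therefore $z=0$, and $v\in S_a$ is a minimizer. It follows that $v^n\to v$ in $L^2$. Convergence of the energies then gives convergence in $\mathcal H$.

This proves existence. By the Cazenave–Lions argument [5], precompactness of all minimizing sequences implies stability of the set of minimizers. By Theorem 1, that set is a single orbit.

**Step 3: the remaining assertions of (b).** Suppose first that all $V_i=0$, so that $E(t\star v)=t^2E(v)$. A positive solution is a minimizer. Its existence therefore implies that $e(a)=0$ is attained, and so $\Gamma(a)=1$.

Conversely, let $\Gamma(a)=1$, so that $e(a)=0$. Choose symmetric decreasing $v^n\in S_a$ with $\|\nabla v^n\|_2=1$ and $\int F((v^n)^2)\to1$. A weak limit $w$ is nonzero and satisfies $E(w)\le0$. By Step 1 it lies in $S_a$, so it is a positive solution.

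Now suppose that the problem is not autonomous. If $\Gamma(a)>1$, concentrating a compactly supported function with $E_0<0$ gives $e(a)=-\infty$.

If $\Gamma(a)=1$, let $w$ be the autonomous solution just constructed. Multiply $t\star w$ by a fixed cutoff equal to $1$ near zero, restore the masses, and let $t\to\infty$. The cutoff errors are exponentially small, so $e(a)\le\sum a_iV_i(0+)$. On the other hand, every positive $v\in S_a$ satisfies
$$E(v)\ge\sum_i\int V_iv_i^2>\sum_ia_iV_i(0+).$$
So for $\Gamma(a)\ge1$ there is no positive minimizer. By Theorem 1, there is no positive solution. ∎

## 7. Proof of Theorem 4

### (a) Prescribed mass, $N\ge3$

Put $p_*=2+4/N$ and
$$b=(1+|x|^2)^{1-N/2},\qquad\psi=1+b,\qquad V=\frac{\Delta\psi}\psi=-N(N-2)\frac{b^{(N+2)/(N-2)}}{1+b}.$$
This potential is smooth, bounded, negative and radially increasing. For $\|u\|_2=1$ and $w=u/\psi$, we have $\|w\|_2\le1$ and
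$$q(u):=\int\big(|\nabla u|^2+Vu^2\big)=\int\psi^2|\nabla w|^2\ge\|\nabla w\|_2^2.$$
Write $E_{p,c}(u)=q(u)-c\int|u|^p$.

For $2<p<p_*$ and $c>0$, the infimum at mass one is finite and negative. It is attained by a positive symmetric decreasing function. Indeed, the weak limit $u$ of a rearranged minimizing sequence has energy at most the infimum. It has full mass because $E_{p,c}(\theta u)<E_{p,c}(u)$ for $\theta>1$. The same argument shows that such minimizers for $c_n\to c>0$ converge in $H^1$, along a subsequence, to a minimizer for $c$.

Let $c_*$ be the largest constant such that $c_*\int|w|^{p_*}\le\|\nabla w\|_2^2$ whenever $\|w\|_2\le1$. It is attained by a Gagliardo–Nirenberg optimizer $\phi$ of mass one. Since $V<0$, we have $E_{p_*,c_*}(\phi)<0$. Fix $c_1\in(0,c_*)$ and $\delta>0$ such that $E_{p,c_1}(\phi)<-\delta$ for all $p$ near $p_*$.

Choose $R$ with $\kappa:=c_1\psi(R)^{p_*}/c_*<1$. Put $\vartheta=(p-2)/(p_*-2)$. By Hölder's inequality, $\int|w|^p\le(q/c_*)^\vartheta$. Use this outside $B_R$, and Sobolev's inequality inside $B_R$. For $c\le c_1$ we obtain
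$$E_{p,c}(u)\ge H_p(q(u)),\qquad H_p(q)=q-\kappa c_*(q/c_*)^\vartheta-Cq^{p/2},$$
with $C$ independent of $p\in(2,p_*]$.

Choose $q_0>0$ with $H_{p_*}>0$ on $(0,q_0]$. By uniform convergence, we can fix $p<p_*$ close to $p_*$ such that $H_p(q_0)>0$ and $H_p>-\delta$ on $[0,q_0]$. Then:

- for $c\in(0,c_1]$, no minimizer has $q=q_0$, since minimizers have negative energy;
- for $c=c_1$, every minimizer has $q>q_0$;
- for small $c$, every minimizer has $q<q_0$, since $q<c\,2^p(q/c_*)^\vartheta$ and $\vartheta<1$.

Consider the two sets of $c\in(0,c_1]$ admitting a symmetric decreasing minimizer with $q\le q_0$, respectively $q\ge q_0$. They are nonempty, relatively closed, and cover the interval. Hence they intersect. At a common value there are two distinct minimizers. ∎

### (b) Prescribed frequencies, $N=3$

By scaling, take $\lambda_2=\mu_2=1\le\mu_1$ and $\lambda_1=\varepsilon^2$. Write $U=U_2$. As in [2], put
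$$\tau=\inf_{\varphi\in\dot H^1\setminus\{0\}}\frac{\int|\nabla\varphi|^2}{\int U^2\varphi^2}\in(0,1).$$
The infimum is attained by a positive radial $\psi$ with $-\Delta\psi=\tau U^2\psi$. Newton's formula gives $\psi\le C/(1+|x|)$.

For small $\varepsilon$,
$$\gamma_2\ge\tau+\frac{\varepsilon^2}{U(0)^2}>\tau,\qquad\gamma_1\ge\frac{\mu_1}{\varepsilon^2U(0)^2}>1.$$
So Lemma 8 applies for all $\beta\in[0,\tau]$, with $\kappa\ge1-\tau^2$.

For a minimal solution $u$, set $w(x)=\varepsilon^{-1}u_1(x/\varepsilon)$. Taking $\varphi=U(\varepsilon\,\cdot)$ in (14) gives
$$\|w\|_4^4=\varepsilon^{-1}\|u_1\|_4^4\le C, \tag{17}$$
uniformly in $\beta\in[0,\tau]$. Also $\frac12\|u_2\|_{H^1}^2\le J(u)=\ell(\beta)\le\ell(0)\le C$. Radial monotonicity therefore gives $w\le C|x|^{-3/4}$ and $u_2^2\le C|x|^{-3}$. Hence
$$-\Delta w+w=\mu_1w^3+Aw,\qquad0\le A=\beta\varepsilon^{-2}u_2(x/\varepsilon)^2\le C\varepsilon|x|^{-3}.$$

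Put $m=U(1)/(2\sqrt{\mu_1})$, where radial functions are evaluated at radius one.

*Claim: for small $\varepsilon$, no minimal solution with $\beta\in[0,\tau]$ has $w(1)=m$.*

Otherwise, take such solutions with $\varepsilon\to0$. By elliptic estimates, a subsequence of the functions $w$ converges locally uniformly away from zero. The limit is a radial function $w_0\ge0$ with $w_0(1)=m$ and
$$-\Delta w_0+w_0=\mu_1w_0^3\quad\text{in }\mathbb R^3\setminus\{0\}.$$
By (17), $w_0\in L^4$. Thus $r^{-2}\int_{B_r}w_0\le Cr^{1/4}\to0$, and a cutoff argument shows that the equation holds in distributions on all of $\mathbb R^3$. Since $w_0^3\in L^{4/3}\subset H^{-1}$, we get $w_0\in H^1$. By [19], $w_0$ is $0$ or $U/\sqrt{\mu_1}$. So $w_0(1)\in\{0,2m\}$, a contradiction. This proves the claim.

At $\beta=0$ we have $u_1=U_1$, so $w(1)=2m$.

At $\beta=\tau$, take $\varphi=\chi_\varepsilon\psi$ in (14), where $\chi_\varepsilon=\chi(\varepsilon\,\cdot)$ and $\chi\in C_c^\infty$ equals $1$ on $B_1$. Then
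$$Q(\varphi)=\int\psi^2\big(|\nabla\chi_\varepsilon|^2+\varepsilon^2\chi_\varepsilon^2\big)\le C\varepsilon,$$
while $\|\varphi\|_4$ is bounded below. Therefore $\|w\|_4^4\le C\varepsilon$. For small $\varepsilon$, every minimal solution at $\beta=\tau$ thus has $w(1)<m$.

Fix such an $\varepsilon$. Consider the two sets of $\beta\in[0,\tau]$ admitting a minimal solution with $w(1)\ge m$, respectively $w(1)\le m$. By Lemma 8(a), they are closed and cover $[0,\tau]$. The point $0$ belongs only to the first, and $\tau$ only to the second. So they meet at some $\beta\in(0,\tau)$. By the claim, the two corresponding positive radial solutions are distinct. ∎
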